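\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}} \newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}} \newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\re}{Re} \DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist} \DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area} \DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\tilde}{\widetilde} \renewcommand{\bar}{\overline}
\title[Circle packing maps between inequivalent surfaces]{Convergence of circle packing maps between conformally inequivalent surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
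The Rodin-Sullivan Theorem and its extensions show that discrete conformal mappings converge to conformal ones. Two closed surfaces of the same genus are usually not conformally equivalent, but there can still be circle packing maps between them if circles are measured in a complex projective structure. We find the limits of these maps under hexagonal refinement, for every Riemann surface of genus at least two. The limits minimize an explicit distortion energy. The rescaled Schwarzian derivatives converge to a holomorphic quadratic differential, and the packings converge locally to a field of Doyle spirals. If all vertices have degree at least six, the minimizer is unique and the whole sequence of maps converges uniformly. No rigidity, fullness, or bound on the radii is assumed. We also deduce that the packings exist on every Riemann surface once the refinement is fine enough.
\end{abstract}

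\maketitle

\section{Introduction}

Rodin and Sullivan \cite{RS} proved Thurston's conjecture that maps between hexagonal circle packings approximate the Riemann mapping. Their theorem was extended to arbitrary combinatorics by He-Schramm \cite{HS96} and to closed surfaces by Bowers-Stephenson \cite{BS}, and it has counterparts for vertex scaling \cite{GLW,LSW,LL}. Glickenstein and Sidbury \cite{GS} gave a convergence criterion for general discrete conformal structures on Riemannian surfaces. Its main hypothesis is a rigidity condition, LDCR, which for hexagonal packings says that the packing is nearly regular at small scales.

In all of these theorems the limit is conformal, so for closed surfaces the conformal type of one side dictates that of the other. Kojima, Mizushima, and Tan \cite{KMT1} observed that complex projective structures, in which round circles still make sense, supply the missing freedom. They conjectured that every closed Riemann surface carries exactly one such packing with a given nerve. Lam \cite{Lam}, working on tori, suggested that the resulting discrete conformal maps might approach a quasiconformal map under refinement. This paper finds the limit in genus at least two.

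Let $T$ be a simplicial triangulation of a closed oriented surface of Euler characteristic $\chi<0$. Let $M$ be the piecewise flat surface in which each face is a unit equilateral triangle, and let $T_n$ be obtained by cutting each face into $n^2$ equilateral triangles. A circle packing with nerve $T_n$ on a Riemann surface $X$ gives a circle packing map $X\to M$ (see Definition \ref{def:packing}).

A real linear function $a$ on the plane determines a \emph{Doyle spiral}, the hexagonal packing with radii $e^{a}$. The logarithms of its centers are given by a real linear map $L_a=a+i\,b(a)$. Its triangles of centers have two shapes, and we put
\begin{equation}\label{eq:s}
s(b(a))=\frac{2}{\sqrt3}\sum_{\alpha}\int_{\pi/3}^{\alpha}\log\tan\frac t2\,dt,
\end{equation}
summed over their six angles. The \emph{energy} of a map $g:X\to M$ with Jacobian $J_g$ is
\[
E(g)=\int_X\ \sup_a\Big\{\tfrac12\,|b(a)\circ dg|^2-s(b(a))\,J_g\Big\}.
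\]
It is nonnegative and vanishes only for conformal maps. By a \emph{minimizer} we mean a minimizer of $E$ among all continuous $W^{1,2}$ maps in the homotopy class given by the markings.

\begin{theorem}\label{thm:main}
Let $X_n\to X$ in Teichm\"uller space, let $h_n:X_n\to M$ be circle packing maps with nerve $T_n$, and let $q_n$ be $-2$ times the Schwarzian derivative of the $n$th projective structure. There are a holomorphic quadratic differential $q_X$ on $X$ and a covector field $a_X$ on $M$, defined almost everywhere and up to sign, that depend only on $T$ and $X$ and for which the following hold.
\begin{enumerate}
\item Every subsequence of $\{h_n\}$ has a subsequence converging uniformly to a minimizer $h:X\to M$. If every vertex of $T$ has degree at least six, then the minimizer is unique and the whole sequence converges.
\item We have $n^{-2}q_n\to q_X$. Over an open subset of $M$ of full measure, each limit $h$ has a real analytic inverse $f$, and $f^*q_X=(L_{a_X})^2$.
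\item For each $m$, the $m$ generations of disks around a point $y\in M$, taken up to M\"obius transformations, converge in measure to $m$ generations of the Doyle spiral with parameter $a_X(y)$.
\item If $X$ is the conformal structure of $M$, then $q_X=0$, $a_X=0$, and $h_n$ converges to the conformal map. Otherwise $q_X\neq0$ and $f$ is nowhere conformal.
\end{enumerate}
\end{theorem}

Here $n$ may tend to infinity through any set of integers. The next theorem shows that one may take $X_n=X$ for any $X$. It is deduced from Theorem \ref{thm:main} and results of Bonsante-Wolf \cite{BW} and Schlenker-Yarmola \cite{SY}.

\begin{theorem}\label{thm:exist}
There is $n_0=n_0(T)$ such that for $n\geq n_0$ every $X$ in Teichm\"uller space carries a circle packing with nerve $T_n$.
\end{theorem}

The proof of Theorem \ref{thm:main} begins with the bound $q_n=O(n^2)$ in Section \ref{sec:dev}. It implies that disks cannot be thin at scale $1/n$, which gives compactness in Section \ref{sec:compact}. The place of a rigidity assumption is taken by Proposition \ref{prop:index}, which compares the packings with all Doyle spirals by means of the fixed point index. In Section \ref{sec:conv} a length-area argument turns this local information into global minimality. Theorem \ref{thm:exist} is proved in Section \ref{sec:exist}. The results we quote are stated in the Appendix.

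\section{Circle packing maps and Doyle spirals}

\subsection{Circle packing maps}
Put $\omega=e^{i\pi/3}$ and $\Lambda=\Z+\Z\omega$. Let $M^\circ$ be $M$ with the vertices of $T$ removed. A \emph{lattice chart} on $M^\circ$ is an orientation preserving local isometry to $\C$ that takes $T$ to the equilateral triangulation with vertex set $\Lambda$. Derivatives of maps to $M$ are always computed in lattice charts.

The closed metric disks of radius $1/(2n)$ about the vertices of $T_n$ pack $M$. We call these disks and the closed interstices between them \emph{cells}, and we lift them to the universal cover $\tilde M$.

Write a marked Riemann surface as $X=\D/\Gamma$. A \emph{projective structure} on $X$ is given by a locally univalent meromorphic function $F$ on $\D$, defined up to M\"obius transformations, whose Schwarzian derivative $\mathcal SF$ is a $\Gamma$-invariant quadratic differential. We put $q=-2\,\mathcal SF$, so that $F=e^z$ would give $q=dz^2$, and $\|q\|=\int_X|q|$. We use the same letter for a map $X\to M$ and its equivariant lift $\D\to\tilde M$.

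\begin{definition}\label{def:packing}
An orientation preserving homeomorphism $h:X\to M$ that respects the markings is a \emph{circle packing map with nerve $T_n$} for the projective structure $F$ if $F\circ h^{-1}$ maps each disk of $\tilde M$ homeomorphically onto a closed round disk in $\hat\C$, and each interstice homeomorphically onto a M\"obius image of a closed ideal triangle. The \emph{circle packing} consists of $F$ and the preimages of the cells.
\end{definition}

The packing determines $h$ to within $1/n$. When $X_n\to X$ we choose Fuchsian representations that converge, and convergence of maps and of quadratic differentials means locally uniform convergence on $\D$.

Let $\mathcal H(X)$ be the set of continuous $W^{1,2}$ maps $X\to M$ in the homotopy class given by the markings. This makes sense because $M$ is bi-Lipschitz to a smooth surface. For $g\in\mathcal H(X)$ we have $dg=0$ almost everywhere on the preimage of a point, and $J_g=0$ almost everywhere on the preimage of a null set. Since $g$ has degree one, smooth approximation gives
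\begin{equation}\label{eq:degree}
\int_X(\varphi\circ g)\,J_g=\int_M\varphi
\end{equation}
for continuous $\varphi$, and hence for bounded Borel $\varphi$.

\subsection{Doyle spirals}
These packings were studied in \cite{BDS}. A \emph{covector} is a real linear map $\C\to\R$, and we write $a\wedge b=\det(a+ib)$. For $\rho\in\R^3$, let $\alpha_j(\rho)$ be the angles of the triangle formed by the centers of three mutually tangent circles of radii $e^{\rho_j}$. If $R$ is its inradius, then $\tan(\alpha_j/2)=Re^{-\rho_j}$. Colin de Verdi\`ere \cite{CdV} showed that $-\sum\alpha_j\,d\rho_j$ is the differential of a convex function $\phi$, whose Hessian is
\begin{equation}\label{eq:hess}
\sum_{j<k}\frac{R}{e^{\rho_j}+e^{\rho_k}}\,(d\rho_j-d\rho_k)^2 .
\end{equation}

Let $(z_1,z_2,z_3)=(0,1,\omega)$, with indices modulo $3$. Given a covector $a$, put $\rho_j=a(z_j)$ and define the covector $b=b(a)$ by
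\begin{equation}\label{eq:b}
b(z_{j+2}-z_{j+1})=\alpha_j(\rho)-\alpha_j(-\rho).
\end{equation}
Put $L_a=a+i\,b(a)$, and define $s$ by \eqref{eq:s} using the six angles $\alpha_j(\pm\rho)$. These constructions commute with rotation by $\omega$. We will also use the hexagon and the norm
\[
N=\{\beta: |\beta(\omega^k)|\leq\pi\text{ for all }k\},\qquad |\xi|_N=\max_{\beta\in N}\beta(\xi).
\]

\begin{lemma}\label{lem:spiral}
\begin{enumerate}
\item The map $b$ is an odd real analytic diffeomorphism onto the interior of $N$, and $\det(L_a-L_{a'})>0$ for $a\neq a'$. As $a\to0$, the map $L_a$ differs by $O(|a|^2)$ from the complex linear map with real part $a$.
\item The function $s$ extends to a continuous convex function on $N$. In the interior it is real analytic with positive definite Hessian, and $s(\beta)=\frac12|\beta|^2+O(|\beta|^3)$. The functional $a\wedge\cdot$ is a subgradient of $s$ at $\beta$ if and only if $\beta=b(a)$.
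\item For $a\neq0$ there is an orientation preserving homeomorphism $\Theta_a$ of $\C$ such that $\exp\circ\,\Theta_a$ maps each cell of the regular packing centered on $\Lambda$ homeomorphically onto a round disk or a bounded interstice. The disk at $\lambda\in\Lambda$ gets radius proportional to $e^{a(\lambda)}$. Moreover $\sup|\Theta_a-L_a|$ is finite and tends to $0$ with $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma(a)=\frac2{\sqrt3}(\phi(\rho)+\phi(-\rho)-2\phi(0))$. Any two covectors satisfy
\[
\dot a\wedge b=-\frac2{\sqrt3}\sum_j\dot a(z_j)\,b(z_{j+2}-z_{j+1}),
\]
so $d\sigma_a(\dot a)=\dot a\wedge b(a)$. By \eqref{eq:hess} the Hessian of $\sigma$ is positive definite, and at $0$ it equals $|\dot a|^2$. Hence $b$ is a diffeomorphism onto an open convex set, and the inequality and the expansion in (1) hold. The image lies in $N$. If the $\rho_j$ are distinct and we replace $a$ by $ta$ with $t\to\infty$, the three numbers \eqref{eq:b} tend to a permutation of $(\pi,0,-\pi)$. These are the vertices of $N$, so (1) follows.

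The Legendre transform $\sigma^*(\beta)=\sup_a(a\wedge\beta-\sigma(a))$ has differential $a\wedge db$ at $b(a)$. Using $\tan(\alpha_j/2)=Re^{-\rho_j}$ and $\sum_j d\alpha_j=0$ in both triangles, we see that this is the differential of \eqref{eq:s}. Thus $\sigma^*=s$ in the interior of $N$, where it is bounded. A lower semicontinuous convex function that is finite on a polygon is continuous there. This proves (2).

For (3), give each face of the lattice the shape determined by the radii $e^{a(\lambda)}$. Each of the six angles occurs once at each vertex, so we obtain a flat metric on which $\Lambda$ acts by similarities. The quotient is a complex affine torus that is not Euclidean, and so its developing map, suitably normalized, is the exponential of a uniformizing coordinate. After matching cells equivariantly, this coordinate is a homeomorphism $\Theta_a$ with $\Theta_a(0)=0$ and $\Theta_a(z+\lambda)=\Theta_a(z)+L\lambda$, where $L$ is real linear and $\re L=a$.

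The number $\im L(1)$ is the angle subtended at the origin by an edge, so it lies in $(-\pi,\pi)$. It is also the angle through which a horizontal row of edges turns at each vertex. The angles on the left of the row are $\alpha_1(\rho)$, $\alpha_3(-\rho)$, and $\alpha_2(\rho)$, so the turn is $\alpha_3(\rho)-\alpha_3(-\rho)$. The other directions are the same, and so $L=L_a$. Finally, two adjacent circles have centers $1$ and $e^{L_a(1)}$, so the images of the cells under $\Theta_a$ have diameter $O(|a|)$ as $a\to0$.
\end{proof}

The spirals with parameters $a$ and $-a$ are related by $z\mapsto1/z$. For $a=0$ the spiral is the regular packing.

\subsection{The energy}
For a real linear map $A:\C\to\C$ put
\begin{equation}\label{eq:W}
W(A)=\max_{\beta\in N}\Big\{\tfrac12|\beta\circ A|^2-s(\beta)\det A\Big\}.
\end{equation}
Then $W(\omega A)=W(A)$ and $W(A\circ c)=|c|^2W(A)$ for $c\in\C$, so $E(g)=\int_XW(dg)$ is well defined on $\mathcal H(X)$. We call $\beta$ \emph{optimal} for $A$ if it attains the maximum.

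\begin{lemma}\label{lem:W}
If $\det A>0$, every optimal $\beta$ has the form $b(a)$ with $L_a\circ A$ complex linear. For $A=L_a^{-1}$ the optimal covectors are exactly $\pm b(a)$. Finally $W(A)\geq0$, with equality exactly when $A$ is complex linear.
\end{lemma}

\begin{proof}
Let $\det A>0$, let $\beta$ be optimal, and choose $a$ so that $(a+i\beta)\circ A$ is complex linear. For $\beta'\in N$, convexity of the square gives
\[
(s(\beta')-s(\beta))\det A\geq\langle\beta\circ A,(\beta'-\beta)\circ A\rangle=\big(a\wedge(\beta'-\beta)\big)\det A .
\]
Hence $\beta=b(a)$ by Lemma \ref{lem:spiral}.

If $A$ is any map that is not complex linear, then $\max_{|\beta|=1}|\beta\circ A|^2>\det A$. The expansion of $s$ at $0$ then shows that $W(A)>0$, so $0$ is not optimal. The remaining claims follow from Mizushima's Theorem \ref{thm:miz}.
\end{proof}

\section{Estimates on the developing maps}\label{sec:dev}

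Until Section \ref{sec:exist}, $(F_n,h_n)$ is a sequence as in Theorem \ref{thm:main}. Constants may depend on $T$, on the sequence, and on a compact subset of $\D$, but not on $n$.

\begin{lemma}\label{lem:bound}
We have $\|q_n\|\leq Cn^2$. Hence $|q_n|\leq Cn^2$ on compact subsets of $\D$.
\end{lemma}

\begin{proof}
We use Theorem \ref{thm:graft} and its notation. Each closed curve is homotopic to a path of $O(n)$ edges of $T_n$, so the measured laminations $\lambda_n/n$ are bounded. Extremal length is continuous and homogeneous of degree two, so $\Ext_{X_n}(\lambda_n)\leq Cn^2$. Therefore $\ell_{Y_n}(\lambda_n)\leq Cn^2$, and the metric $\varrho_n$ has area at most $Cn^2$. On a round disk $D$ the inverse of $F_n$ is univalent, so the Kraus-Nehari inequality gives $|q_n|\leq3\varrho_D^2$. Taking the infimum over $D$ and integrating gives the result.
\end{proof}

The next lemma is the classical Liouville-Green approximation (see \cite{Olver}).

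\begin{lemma}\label{lem:wkb}
Suppose $t_n\to\infty$, $t_n^{-2}q_n\to q$, and $q(x_0)\neq0$. Let $\zeta$ be a coordinate centered at $x_0$ with $d\zeta^2=q$. After composing with M\"obius transformations, we have $F_n=\exp(t_n\zeta_n)$ on a fixed neighborhood of $x_0$, where $\zeta_n\to\zeta$ uniformly.
\end{lemma}

\begin{proof}
Let $\xi=\xi_n\to\zeta$ be coordinates centered at $x_0$ with $d\xi^2=t_n^{-2}q_n$. By the chain rule for the Schwarzian, $F_n$ is a quotient of two solutions of $y''=(t_n^2/4+r_n(\xi))y$, where $r_n$ is uniformly bounded on a fixed disk $|\xi|\leq\delta$. The function $e^{t_n\xi/2}\eta(\xi)$ is a solution if
\[
\eta(\xi)=1+\frac1{t_n}\int_{-\delta}^{\xi}\big(1-e^{-t_n(\xi-z)}\big)r_n(z)\eta(z)\,dz .
\]
On the straight path of integration $\re(\xi-z)\geq0$, so the contraction principle gives a holomorphic solution $\eta=1+O(1/t_n)$. By symmetry there is a solution $e^{-t_n\xi/2}(1+O(1/t_n))$. We take their quotient.
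\end{proof}

We do not know that the disks are small in $X$, so a chain of disks may leave such a neighborhood and return. The next lemma shows that this gives no shortcut. For a locally univalent $F$, a \emph{circular arc} is an arc in $\D$ that $F$ maps homeomorphically into a circle. Let $k(x,y)$ be the least number of circular arcs in a path from $x$ to $y$.

\begin{lemma}\label{lem:wind}
Suppose $F=e^w$ on $U\subset\D$, where $w$ maps $U$ conformally onto a rectangle with horizontal and vertical sides. Then for $x,y\in U$,
\[
k(x,y)-2\leq|\im w(x)-\im w(y)|\leq18\pi\,(k(x,y)+2).
\]
\end{lemma}

\begin{proof}
Horizontal segments and vertical segments of length at most $1$ are circular arcs, which gives the first inequality.

For the second, put $m=k(x,y)+2$. Adding two horizontal segments to a path from $x$ to $y$ and taking shortcuts, we get a simple path $\gamma$ of at most $m$ circular arcs that joins the ends of a vertical segment $I$ of length $|\im w(x)-\im w(y)|$. For a generic position of $I$, no arc of $\gamma$ develops into the circle containing $F(I)$, so $\gamma$ meets $I$ in at most $2m$ points. These cut $\gamma$ into paths $\gamma_j$ of $m_j$ arcs, with $\sum m_j\leq3m$. Each $\gamma_j$ forms a Jordan curve with a segment $I_j\subset I$, and the $I_j$ cover $I$.

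Orient one of these curves positively. Replacing $F$ by $1/F$ if necessary, we may assume that $F(I_j)$ runs counterclockwise, so that it turns through the angle $|I_j|$. An arbitrarily small M\"obius perturbation removes any poles from the curve. Since $F'$ has no zeros, the argument principle shows that the developed curve turns through at most $2\pi$ in total. Each of the other arcs contributes at least $-2\pi$ and each corner at least $-\pi$. Thus
\[
|I_j|\leq2\pi+2\pi m_j+\pi(m_j+1)\leq6\pi m_j,
\]
and we sum over $j$.
\end{proof}

\section{Compactness of circle packing maps}\label{sec:compact}

We use the length-area method for fat sets, as in \cite{Sch}, except that here the disks are known to be fat only below the scale $1/n$. Balls, diameters, and areas in $\D$ are Euclidean.

\begin{lemma}\label{lem:fat}
For each compact $K\subset\D$ there is $c>0$ with the following property. If $D$ is a disk of the $n$th packing, $x\in D\cap K$, $t\leq c/n$, and $D\not\subset B(x,t)$, then $\Area(D\cap B(x,t))\geq t^2/12$.
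\end{lemma}

\begin{proof}
Normalize $F_n$ by $F_n(x)=F_n''(x)=0$ and $F_n'(x)=1$. Then $F_n'=y^{-2}$, where $y''=q_ny/4$, $y(x)=1$, and $y'(x)=0$. By Lemma \ref{lem:bound}, $|F_n'-1|\leq1/2$ on $\bar B(x,c/n)$ if $c$ is small. The round disk $F_n(D)$ contains $0$ and a point of modulus at least $t/2$, so it contains a Euclidean disk $D'\ni0$ of diameter $t/2$. Also $D'\subset F_n(\bar B(x,t))$. The two resulting inverse branches of $F_n$ on $D'$ agree at $0$, hence everywhere. Their image has area at least $\frac49\Area(D')\geq t^2/12$.
\end{proof}

\begin{proposition}\label{prop:compact}
The maps $h_n:\D\to\tilde M$ are equicontinuous, and a subsequence converges to a map $h\in\mathcal H(X)$. The limit is differentiable almost everywhere on $h^{-1}(M^\circ)$, and the preimage in $\D$ of each continuum in $\tilde M$ is a continuum.
\end{proposition}

\begin{proof}
Choose a point in each disk equivariantly, and let $\nu_n$ be the measure that gives each of these points mass $n^{-2}$. These measures are locally uniformly bounded. We work on a compact subset of $\D$, and call a disk small if its diameter is at most $c/n$ and large otherwise.

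Fix $x$ and a small $r$, and let $n\geq2c/r$. By Lemma \ref{lem:fat}, a ball of radius $c/n$ meets boundedly many large disks, so each circle $\partial B(x,t)$ with $r\leq t\leq2r$ meets at most $Cnr$ of them. The small disks that meet these circles lie in $A_r=\{z:r/2\leq|z-x|\leq3r\}$. There are at most $n^2\nu_n(A_r)$ of them, and Lemma \ref{lem:fat} gives $\sum(\diam D)^2\leq Cr^2$. Averaged over $t$, the number that meet $\partial B(x,t)$ is therefore at most
\[
r^{-1}\sum\diam D\leq Cn\,\nu_n(A_r)^{1/2}.
\]
A connected set meeting $m$ disks has image of diameter at most $2(m+1)/n$. So for some $t\in[r,2r]$,
\begin{equation}\label{eq:circle}
\diam h_n(\partial B(x,t))\leq C\big(r+\nu_n(A_r)^{1/2}\big).
\end{equation}
A Jordan curve of small diameter in $\tilde M$ bounds a disk of comparable diameter. The annuli $A_r$ with $r=7^{-j}$, $j_0\leq j<2j_0$, are disjoint, so one of them has mass at most $C/j_0$. Equicontinuity follows.

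In particular, each generator of $\pi_1(M)$ moves $h_n(0)$ a bounded distance. Since $\pi_1(M)$ acts properly and cocompactly and has trivial center, the points $h_n(0)$ are bounded. We may therefore assume that $h_n\to h$ and $\nu_n\to\nu$. By \eqref{eq:circle},
\[
\big(\diam h(B(x,r))\big)^2\leq C\big(r^2+\nu(\bar B(x,3r))\big)
\]
for small $r$. At almost every $x$ the right side is $O(r^2)$, so Stepanov's Theorem gives differentiability. In a bi-Lipschitz chart of $M$, the mollification of $h$ at scale $r$ has gradient at most $Cr^{-1}\diam h(B(x,r))$. This is bounded in $L^2$ by Fubini's Theorem, so $h\in W^{1,2}$. The last claim holds for any proper map that is a uniform limit of homeomorphisms.
\end{proof}

Suppose that $h$ has an invertible differential $A$ at $x$. The preimage of a small closed ball about $h(x)$ is connected and misses a circle of comparable radius about $x$. It follows that $h^{-1}(h(x))=\{x\}$ and that
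\begin{equation}\label{eq:inverse}
x'=x+A^{-1}\xi+o(|\xi|)\qquad\text{for all }x'\in h^{-1}(h(x)+\xi).
\end{equation}

\section{Estimates on the distortion of the limit}

Pass to a subsequence such that $h_n\to h$, $n^{-2}q_n\to q$, and one of the following holds.
\begin{enumerate}
\item[(A)] $q\neq0$. In this case put $t_n=n$.
\item[(B)] $q=0$, $t_n:=\|q_n\|^{1/2}\to\infty$, and $t_n^{-2}q_n$ converges.
\item[(C)] The sequence $q_n$ converges.
\end{enumerate}
Every point outside a discrete set is then the center of a coordinate $\zeta$, with coordinates $\zeta_n\to\zeta$, in which $F_n$ can be normalized to be $\exp(t_n\zeta_n)$ in cases (A) and (B), or $\zeta_n$ in case (C). We call this a \emph{normal chart}.

The following adapts the fixed point argument of He-Schramm \cite{HS96}.

\begin{proposition}\label{prop:index}
Suppose that $h(x_0)\in M^\circ$ and that $h$ has differential $A$ at the center $x_0$ of a normal chart. Then $\det(I-BA)\geq0$ for every $B=L_a$ in case (A), and for every complex linear $B$ in cases (B) and (C).
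\end{proposition}

\begin{proof}
We may assume $B\neq0$. In case (C) put $\Xi_n=B$. Otherwise put $\Xi_n(z)=t_n^{-1}\Theta_{a_n}(nz)$, where $a_n=(t_n/n)\re B$. By Lemma \ref{lem:spiral}, $\Xi_n\to B$ locally uniformly. For constants $\kappa_n\to-Bh(x_0)$, define
\[
\phi_n=\zeta_n^{-1}\circ(\Xi_n\circ h_n+\kappa_n)
\]
on the union of the cells that $h_n$ maps into a small fixed neighborhood of $h(x_0)$. These cells need not lie in the chart. Their images do, they have diameters tending to zero, and they are round disks and interstices for the projective structure $F_n$.

Any two interstices are M\"obius equivalent, with a prescribed cyclic matching of the corners. So we may change $\phi_n$ within cells to make it holomorphic on each interstice. It is then piecewise smooth on the boundaries of the cells, and for generic $\kappa_n$ it has no fixed point on them.

Suppose $\det(I-BA)<0$. On a small closed ball $O$ about $x_0$, the map $\zeta-B(h-h(x_0))$ vanishes only at $x_0$ and has degree $-1$. So for large $n$ the fixed points of $\phi_n$ in $O$ are close to $x_0$ and have total index $-1$. If a cell $D$ contains one of them, then $\phi_n(D)\subset O$, so all fixed points in $D$ lie in $O$. Hence some cell $D$ has negative total index.

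This cell is not an interstice, since there $\phi_n$ is holomorphic. So $D$ and $D'=\phi_n(D)$ are round disks that meet. The set $F_n(D)\cap F_n(D')$ is connected, so the two inverse branches of $F_n$ agree on it. Thus $F_n$ is injective on $D\cup D'$, and the image is not all of $\hat\C$ because $\D$ contains no sphere. We may therefore regard $D$ and $D'$ as Euclidean disks, and Lemma \ref{lem:HS} gives a contradiction.
\end{proof}

Define
\[
\mathcal A=\{L_a^{-1}:a\neq0\}\cup\{A: A(1)=0,\ |A(i)|_N\leq1\}.
\]
This set is invariant under $A\mapsto\omega A$.

\begin{corollary}\label{cor:diff}
If $q=0$, then $h$ is a conformal isomorphism. If $q\neq0$, then $A\in\mathcal A$ at every point as in Proposition \ref{prop:index}, and so $dh\in\mathcal A$ almost everywhere.
\end{corollary}

\begin{proof}
Let $q=0$ and write $Az=\mu z+\mu'\bar z$. Then $|1-c\mu|\geq|c\mu'|$ for all $c\in\C$, so $\mu'=0$. By Weyl's Lemma $h$ is holomorphic on $h^{-1}(M^\circ)$, and by Rad\'o's Theorem it is holomorphic everywhere. It has degree one, so it is an isomorphism.

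Let $q\neq0$. If $A$ is invertible, write $A^{-1}=a_0+ib_0$. The function $a\mapsto(a_0-a)\wedge(b_0-b(a))$ does not change sign and vanishes at $a_0$. Its differential there is therefore zero, which says that $b_0=b(a_0)$. If $A$ is singular, then for every $a$,
\[
0\leq\det(I-L_aA)=1-a(A(1))-b(a)(A(i)).
\]
Since $b$ is bounded, this forces $A(1)=0$, and then $|A(i)|_N\leq1$.
\end{proof}

\section{Convergence}\label{sec:conv}

Until Section \ref{sec:local} we assume that $q\neq0$. We compute in coordinates $\zeta=u+iv$ with $d\zeta^2=q$, so $X$ has area $\|q\|$.

Let $G\subset M^\circ$ be the image of the set of points at which $q\neq0$ and $h$ has an invertible differential. It has full measure by \eqref{eq:degree}. Each point of $G$ has a single preimage, so the equation $dh=L_a^{-1}$ defines a nonvanishing covector field $a$ on $G$, up to sign. We write $b=b(a)$.

\subsection{The transverse measure descends to $M$}
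For $x,y\in\D$, let $d_q(x,y)$ be the infimum of $\int|dv|$ over paths from $x$ to $y$. We use the facts in Proposition \ref{prop:strebel}.

\begin{lemma}\label{lem:descend}
There is $C$ such that $d_q(x,y)\leq C\dist(h(x),h(y))$ for all $x,y\in\D$.
\end{lemma}

\begin{proof}
Let $k_n$ be the function $k$ of Lemma \ref{lem:wind} for $F_n$. Two points of a cell are joined by a circular arc, so
\[
k_n(x,y)\leq C\big(1+n\dist(h_n(x),h_n(y))\big),
\]
where $C$ depends only on $T$. If $x$ and $y$ lie on the same regular horizontal trajectory, then applying Lemma \ref{lem:wind} in finitely many normal charts gives $k_n(x,y)=o(n)$. Now let $l$ and $l'$ be regular horizontal trajectories that pass through a small rectangle in a normal chart at heights $v$ and $v'$. The other half of Lemma \ref{lem:wind} and the triangle inequality for $k_n$ give, in the limit,
\begin{equation}\label{eq:leaves}
|v-v'|\leq C\dist(h(l),h(l')).
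\end{equation}

Given $x$, $y$, and $\epsilon>0$, choose regular horizontal trajectories $l_1,\dots,l_m$ that cross the $|q|$-geodesic from $x$ to $y$ transversally, in this order. We can arrange that the consecutive pairs to which \eqref{eq:leaves} applies have height differences summing to at least $d_q(x,y)-\epsilon$. Each $l_j$ separates $x$ from $y$ and from $l_{j+1}$.

Let $\gamma$ be a shortest path from $h(x)$ to $h(y)$, with unit speed. The sets $h^{-1}(\gamma[0,t])$ are continua containing $x$, and the last contains $y$. So $\gamma$ meets every $h(l_j)$, and the first times $\tau_j$ at which it does so are nondecreasing. By \eqref{eq:leaves},
\[
d_q(x,y)-\epsilon\leq C\sum_j(\tau_{j+1}-\tau_j)\leq C\dist(h(x),h(y)).\qedhere
\]
\end{proof}

Thus $\delta(h(x),h(y))=d_q(x,y)$ defines an invariant pseudometric $\delta\leq C\dist$ on $\tilde M$. By \eqref{eq:inverse},
\begin{equation}\label{eq:delta1}
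\delta(y,y+\xi)=|b_y(\xi)|+o(|\xi|)\qquad\text{for }y\in G.
\end{equation}
Each function $\delta(y,\cdot)$ is therefore Lipschitz with differential in $N$ almost everywhere. Hence
\begin{equation}\label{eq:delta2}
\delta(y,y+\xi)\leq|\xi|_N\qquad\text{for }y\in M^\circ\text{ and small }\xi .
\end{equation}

\subsection{The limit minimizes the energy}
The next proof follows the pattern of Teichm\"uller's uniqueness theorem.

\begin{proposition}\label{prop:min}
The map $h$ is a minimizer, and $E(h)=\frac12\|q\|-\int_Ms(b)>0$. Every minimizer $g$ satisfies $dg\in\mathcal A$ almost everywhere, and $(L_{a\circ g}\circ dg)^2=q$ almost everywhere on $\{J_g>0\}$.
\end{proposition}

\begin{proof}
Where $dh=L_a^{-1}$, Lemma \ref{lem:W} gives $W(dh)=\frac12-s(b)J_h>0$. Almost everywhere else, Corollary \ref{cor:diff} gives $J_h=0$ and $W(dh)\leq\frac12$. By \eqref{eq:degree},
\begin{equation}\label{eq:upper}
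0<E(h)\leq\tfrac12\|q\|-\int_Ms(b).
\end{equation}

Now let $g\in\mathcal H(X)$, with partial derivatives $g_u$ and $g_v$. Put $\beta(x)=b_{g(x)}$ if $g(x)\in G$. Otherwise choose $\beta(x)\in N$ measurably with $\beta(g_v)=|g_v|_N$. Almost every vertical trajectory is regular, and $g$ is absolutely continuous along it. Let $I\subset\D$ be a segment of length $t$ on such a trajectory. The ends of $h(I)$ are at $\delta$-distance $t$, and $\dist(g,h)$ is bounded by equivariance. So \eqref{eq:delta1} and \eqref{eq:delta2} give
\[
\int_I|\beta(g_v)|\,dv\geq t-C_g .
\]
The vertical flow preserves area on the double cover on which the foliation is oriented. Averaging over $I$ and letting $t\to\infty$, we get $\int_X|\beta(g_v)|\geq\|q\|$, and hence $\int_X\beta(g_v)^2\geq\|q\|$. Since $J_g=0$ almost everywhere outside $g^{-1}(G)$, \eqref{eq:W} and \eqref{eq:degree} give
\[
E(g)\geq\int_X\Big(\tfrac12\beta(g_u)^2+\tfrac12\beta(g_v)^2-s(\beta)J_g\Big)\geq\tfrac12\|q\|-\int_Ms(b).
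\]
With \eqref{eq:upper}, this proves the first claim.

If $g$ is a minimizer, then equality holds throughout. So almost everywhere $\beta$ is optimal for $dg$ and $\beta\circ dg=\pm dv$. Where $J_g=0$, this forces $g_u=0$ and $|g_v|_N=1$. Where $J_g\neq0$, the covector $\beta=b_{g(x)}$ is interior to $N$. Then $J_g>0$, since otherwise the function maximized in \eqref{eq:W} would be strictly convex. By Lemma \ref{lem:W}, $L_a\circ dg$ is complex linear. Its imaginary part is $\pm dv$, so it equals $\pm d\zeta$.
\end{proof}

\begin{corollary}\label{cor:indep}
If another sequence of packings with the same limit $X$ produces $h'$, $q'\neq0$, and $a'$, then $q'=q$ and $a'=\pm a$ almost everywhere.
\end{corollary}

\begin{proof}
The map $h'$ is a minimizer. So almost everywhere on $\{J_{h'}>0\}$ we have both $(L_a\circ dh')^2=q$ and $(L_{a'}\circ dh')^2=q'$. By Theorem \ref{thm:miz} and \eqref{eq:degree}, $a'=\pm a$ almost everywhere. Thus $q=q'$ on a set of positive measure, and hence everywhere.
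\end{proof}

\subsection{Uniqueness of the minimizer}

\begin{lemma}\label{lem:det}
If $A,A'\in\mathcal A$, then $\det(A'-A)\geq0$. Equality holds only if $A=A'$ or both are singular.
\end{lemma}

\begin{proof}
If $A=L_a^{-1}$ and $A'=L_{a'}^{-1}$, the determinant is $\det(L_a-L_{a'})\det A\det A'$, and Lemma \ref{lem:spiral} applies. If $A=L_a^{-1}$ and $A'$ is singular, it is $(1-b(a)(A'(i)))\det A$, which is positive because $b(a)$ is interior to $N$. If both are singular, then both vanish on $1$.
\end{proof}

\begin{proposition}\label{prop:unique}
If every vertex of $T$ has degree at least six, the minimizer is unique.
\end{proposition}

\begin{proof}
Let $g$ and $g'$ be minimizers, with Jacobians $J$ and $J'$. The space $\tilde M$ is CAT(0), so there is a unique geodesic $\gamma_x:[0,1]\to\tilde M$ from $g(x)$ to $g'(x)$. Let $\ell(x)$ be its length and let $\xi(x)$ and $\xi'(x)$ be its initial and final velocities. Geodesics depend in a Lipschitz way on their ends, so in lattice charts $\xi$ is continuous and locally $W^{1,2}$ on $g^{-1}(M^\circ)$. Define a $2$-form on $X$ by $\Omega=\im(d\bar\xi\wedge dg)$ on this set and $\Omega=0$ elsewhere. Define $\Omega'$ from $\xi'$ and $g'$ in the same way.

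Where $\gamma_x$ avoids the vertices, a lattice chart along it gives $\xi=\xi'=g'-g$, so
\begin{equation}\label{eq:type1}
\Omega'-\Omega=2\det(dg'-dg)\geq0 .
\end{equation}

Next consider the set where $\gamma_x$ has a given first vertex, at distance $r$ from $g(x)$, and a given last vertex, at distance $r'$ from $g'(x)$. There $\xi$ points toward the first vertex, $\xi'$ points away from the last, and $\ell-r-r'$ is constant. Sobolev functions that agree on a set have the same derivatives almost everywhere on it, so we may differentiate these relations. Let $\tau$ and $\tau'$ be the directions of $\xi$ and $\xi'$, and put $A=\bar\tau\,dg$ and $A'=\bar{\tau'}\,dg'$. Then
\[
d\ell=\re(A'-A),\qquad \bar\tau\,d\xi=d\ell-i\,\frac{\ell}{r}\im A,\qquad \bar{\tau'}\,d\xi'=d\ell+i\,\frac{\ell}{r'}\im A',
\]
and therefore
\[
\Omega'-\Omega=\det(A'-A)+\frac\ell r\,J+\frac\ell{r'}\,J' .
\]
(Where $r=0$ we have $dg=0$ almost everywhere and the terms containing it are omitted; likewise for $r'$.) For $|\kappa|=1$ we can write $\det(dg'-\kappa\,dg)=J+J'-m(\kappa)$ with $m$ real linear. By Lemma \ref{lem:det}, $m(\omega^k)\leq J+J'$ for every $k$, so $m(\kappa)\leq\frac2{\sqrt3}(J+J')$. Since $r,r'\leq\ell$,
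\begin{equation}\label{eq:type2}
\Omega'-\Omega\geq\Big(2-\frac2{\sqrt3}\Big)(J+J')\geq0 .
\end{equation}

These formulas and \eqref{eq:degree} show that $\Omega$ and $\Omega'$ are integrable. Let $\psi$ be a cutoff on $M$ that vanishes within $\epsilon$ of the vertices and equals $1$ beyond $2\epsilon$, with gradient $O(1/\epsilon)$. Since $\Omega=d\im(\bar\xi\,dg)$ on $g^{-1}(M^\circ)$, integration by parts gives
\[
\Big|\int_X(\psi\circ g)\,\Omega\Big|\leq\max\ell\int_X(|\nabla\psi|\circ g)\,J=\max\ell\int_M|\nabla\psi|=O(\epsilon).
\]
So $\int\Omega=0$, and similarly $\int\Omega'=0$. By \eqref{eq:type1}, \eqref{eq:type2}, and Lemma \ref{lem:det}, at almost every point either $d\ell=0$ or $g_u=g'_u=0$. In particular $\ell_u=0$.

A regular horizontal trajectory in $\D$ is unbounded and $g$ is proper. So any point on one lies in a long thin rectangle in which $g$ is nonconstant on every horizontal segment. In this rectangle $\ell$ is a function of $v$ alone, and on almost every horizontal segment $g_u\neq0$ on a set of positive length. Hence $d\ell=0$ in the rectangle. Regular trajectories have full measure, so $\ell$ is constant.

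If $\ell>0$, give $M$ a hyperbolic metric. The direction of the hyperbolic geodesic from $g(x)$ to $g'(x)$ is then a nonvanishing section of $g^*TM$, whose Euler number is $\chi\neq0$. This is impossible, so $g=g'$.
\end{proof}

\subsection{Regularity of the limit}
The use of Savin's theorem for a functional with a constraint on the gradient follows De Silva-Savin \cite{DS}.

\begin{proposition}\label{prop:reg}
The set $G$ is open, and $h:h^{-1}(G)\to G$ is a real analytic diffeomorphism.
\end{proposition}

\begin{proof}
Let $y_0=h(x_0)\in G$. By \eqref{eq:inverse} and Lemma \ref{lem:descend}, there is a Lipschitz function $\hat v$ near $y_0$ with $\hat v\circ h=v$. It has differential $b$ at each point of $G$. Let $\varphi$ be Lipschitz, with small support near $y_0$ and with $d\hat v+d\varphi\in N$ almost everywhere. By Lemma \ref{lem:spiral} and \eqref{eq:degree},
\begin{align*}
\int\big(s(d\hat v+d\varphi)-s(d\hat v)\big)&\geq\int a\wedge d\varphi=\int_{\{J_h>0\}}(\varphi\circ h)_v\\
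&=-\int_{\{J_h=0\}}(\varphi\circ h)_v=\int_{\{J_h=0\}}\Big(1-\big((\hat v+\varphi)\circ h\big)_v\Big).
\end{align*}
The last integrand is nonnegative because $|h_v|_N\leq1$ where $J_h=0$. So $\hat v$ locally minimizes $\int s(d\hat v)$.

It follows that a smooth strict supersolution $\psi$ of $\tr(D^2s(d\psi)D^2\psi)=0$, with $d\psi$ interior to $N$, cannot touch $\hat v$ strictly from above. Indeed, by convexity of $s$, replacing $\hat v$ by $\min(\hat v,\psi-\epsilon)$ near the point of contact would lower the integral. The same holds from below. Thus $\hat v$ is a viscosity solution of this equation after $D^2s$ is multiplied by a cutoff supported inside $N$ and equal to $1$ near $b_{y_0}$. By Theorem \ref{thm:savin} and elliptic regularity, $\hat v$ is real analytic near $y_0$.

Near $x_0$ we now have $d\hat v(h_v)=1$ with $d\hat v$ interior to $N$, so $|h_v|_N>1$. By Corollary \ref{cor:diff}, $dh=L_{a\circ h}^{-1}$ almost everywhere there, where $a$ is the real analytic field with $b(a)=d\hat v$. So $h$ is a $C^1$ diffeomorphism near $x_0$ whose inverse has the analytic differential $L_a$.
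\end{proof}

\subsection{Local convergence to spirals}\label{sec:local}
We now allow $q=0$. In that case put $a=0$, and let $G$ be the set of points of $M^\circ$ whose preimage has a normal chart.

For $y\in M^\circ$ and large $n$, let $P_n^m(y)$ be the family of developed disks within $m$ edges of a vertex of $T_n$ nearest to $y$. We index it by points of $\Lambda$ using a lattice chart, and we apply the M\"obius transformation that puts the disks at $0$, $1$, and $\omega$ in a fixed position. Let $P^m_a$ be the same part of the spiral with parameter $a$, normalized in the same way.

\begin{proposition}\label{prop:local}
The functions $y\mapsto P_n^m(y)$ converge in measure to $y\mapsto P^m_{a(y)}$.
\end{proposition}

\begin{proof}
Fix $y_0=h(x_0)\in G$, put $a_0=a(y_0)$, and normalize $F_n$ in a normal chart at $x_0$. Then $n^{-1}\log|F_n'|$ converges uniformly to $\re\zeta$ if $q\neq0$, and to $0$ otherwise. In this proof $o(1)$ refers to the limit $n\to\infty$ followed by $\epsilon\to0$.

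For a vertex $p$ of $T_n$ in $B(y_0,3\epsilon)$, the disk $D_p$ lies in the chart by \eqref{eq:inverse}, and on it $n^{-1}\log|F_n'|=a_0(p-y_0)+\epsilon\,o(1)$. Let $e^{\rho_p}$ be the Euclidean radius of $F_n(D_p)$, and put
\[
\eta_p=\rho_p-n\,a_0(p-y_0).
\]
Both terms on the right are logarithms of radii with angle sum $2\pi$ at each vertex, so by \eqref{eq:hess} the function $\eta$ satisfies the maximum and minimum principles.

Since $\pi e^{2\rho_p}=\int_{D_p}|F_n'|^2$, we have $|\eta_p|\leq\epsilon n\,o(1)$ whenever $\Area(D_p)\geq n^{-6}$. By Lemma \ref{lem:fat} the other disks have diameter $O(n^{-3})$. A connected cluster of them has diameter $O(1/n)$, so by equicontinuity its image in $M$ has diameter tending to zero. The maximum and minimum principles now give $|\eta_p|\leq\epsilon n\,o(1)$ throughout $B(y_0,2\epsilon)$.

For a face $\Delta$, let $\alpha_{\Delta,p}$ and $\alpha^0_{\Delta,p}$ be its angles for the two sets of radii, and put
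\[
\mu_\Delta=\sum_{p\in\Delta}(\alpha^0_{\Delta,p}-\alpha_{\Delta,p})\,\eta_p .
\]
By \eqref{eq:hess}, $\mu_\Delta\geq0$, and $\mu_\Delta\geq c(\theta,a_0)>0$ if $\eta$ oscillates by at least $\theta$ on $\Delta$. Let $\psi\geq0$ equal $1$ on $B(y_0,\epsilon)$, vanish outside $B(y_0,3\epsilon/2)$, and have Lipschitz constant $2/\epsilon$. Since the angle sums agree,
\[
\sum_\Delta\sum_{p\in\Delta}\psi(p)\,(\alpha^0_{\Delta,p}-\alpha_{\Delta,p})\,\eta_p=0 .
\]
Replacing $\psi(p)$ by the value of $\psi$ at the center of $\Delta$ changes this sum by at most $C\epsilon n\max|\eta|=(\epsilon n)^2o(1)$. So for each $\theta$, the proportion of faces in $B(y_0,\epsilon)$ on which $\eta$ oscillates by at least $\theta$ is $o(1)$.

Ratios of radii determine $P_n^m$ continuously, and $a$ is continuous at $y_0$. Hence the set $Z_n$ on which $P_n^m(y)$ and $P^m_{a(y)}$ differ by more than a fixed amount satisfies $\Area(Z_n\cap B(y_0,\epsilon))=\epsilon^2o(1)$. By Lebesgue's differentiation theorem, every weak limit of the indicator functions of the $Z_n$ is zero.
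\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:bound} and Proposition \ref{prop:compact}, every subsequence has a subsequence with limits $h$ and $q$ as above. If $q=0$, then $h$ is conformal by Corollary \ref{cor:diff}. If $q\neq0$, then the minimum of $E$ is positive by Proposition \ref{prop:min}, so $\mathcal H(X)$ contains no conformal map. Thus $q=0$ exactly when $X$ is the conformal structure of $M$.

In that case the minimum of $E$ is zero. By Lemma \ref{lem:W} and the proof of Corollary \ref{cor:diff}, it is attained only by the conformal map. Otherwise $q$ and $\pm a$ depend only on $T$ and $X$ by Corollary \ref{cor:indep}. Then (1) follows from Propositions \ref{prop:min} and \ref{prop:unique}, (2) from Proposition \ref{prop:reg}, and the last claim of (4) from Theorem \ref{thm:miz}. In both cases (3) follows from Proposition \ref{prop:local}.
\end{proof}

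\section{Circle packings on a given Riemann surface}\label{sec:exist}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $d=3|\chi|$ be the dimension of the Teichm\"uller space $\mathcal T$, and trivialize the bundle of quadratic differentials as $\mathcal T\times\R^d$. Let $\mathcal C_n$ be the space of circle packings with nerve $T_n$. Define $(\pi_n,Q_n):\mathcal C_n\to\mathcal T\times\R^d$ by sending a packing to $(X,n^{-2}q)$. By Theorem \ref{thm:BWSY}, $\mathcal C_n$ is a $d$-manifold, this map is an immersion, and $\pi_n$ is proper. It suffices to show that $\pi_n$ has odd degree for large $n$.

By Theorem \ref{thm:KAT}, $Q_n$ has exactly one zero, the hyperbolic packing. We claim that it is nondegenerate. Take a path of packings through it along which $Q_n=O(t^2)$. The holonomies then agree to first order with those of the hyperbolic surfaces $X_t$. Keeping one developed circle for each vertex, we obtain hyperbolic circles on $X_t$, of radii $r_p(t)$, whose centers are at distance $r_p+r_{p'}+O(t^2)$ along each edge. The angle sums are $2\pi$, so $\dot r_p(0)=0$ by Theorem \ref{thm:KAT}. The edge lengths, and hence $X_t$, are therefore stationary. Since $(\pi_n,Q_n)$ is an immersion, the path has zero velocity, which proves the claim.

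The $T_n$ have bounded degree, so by the Ring Lemma \cite{RS} the hyperbolic packings lie on surfaces that are uniformly quasiconformal to $M$. Choose a closed ball $B\subset\mathcal T$ whose interior contains all of these surfaces and $M$. Then $Q_n$ has odd degree over $0$ on $\pi_n^{-1}(B)$.

Let $K$ be the set of accumulation points of the images $(\pi_n,Q_n)(\pi_n^{-1}(B))$ as $n\to\infty$. By Lemma \ref{lem:bound} and Theorem \ref{thm:main}, $K$ is compact and is the graph of $X\mapsto q_X$ over a compact subset of $B$. This function is therefore continuous, and for some $\epsilon>0$ it has norm at least $4\epsilon$ at those points of $\partial B$ where it is defined. Choose a smooth map $Q:\mathcal T\to\R^d$ within $\epsilon$ of it, with nondegenerate zeros, none of them on $\partial B$. For large $n$,
\[
|Q_n-Q\circ\pi_n|<2\epsilon<|Q_n|\qquad\text{on }\pi_n^{-1}(\partial B).
\]
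So $Q\circ\pi_n$ also has odd degree over $0$ on $\pi_n^{-1}(B)$. Modulo $2$, that degree is the number of zeros of $Q$ in $B$ times the degree of $\pi_n$. Hence $\pi_n$ has odd degree.
\end{proof}

\section{Discussion}

Convergence of hyperbolic packings under hexagonal refinement, due to Bowers-Stephenson \cite{BS}, corresponds to the case $q_n=0$ of Theorem \ref{thm:main}. The theorem shows exactly how far that result extends: when the $X_n$ converge, the limit is conformal if and only if $q_n=o(n^2)$. In that case local regularity of the packing, which is what LDCR assumes in \cite{GS}, holds automatically in measure and up to M\"obius transformations. For every other $X$ it fails at all but a vanishing proportion of the vertices, and the spiral $a_X$ takes the place of the regular packing.

Nonconformal limits of circle packing maps were obtained by He \cite{He}, who chose the combinatorics to fit a given Beltrami coefficient. Here the combinatorics is fixed, and the packing selects the Beltrami coefficient. The closest earlier results are on tori, where Mizushima \cite{Miz} and Lam \cite{Lam,Lam2} described the packings and patterns with a fixed nerve. Mizushima's theorem is the local model for our limit. In higher genus, the works \cite{KMT1,KMT2,SY,BW} also concern a fixed nerve. We do not assume the conjecture of Kojima, Mizushima, and Tan, and we do not address uniqueness of the packing for fixed $n$. The relation between a large Schwarzian derivative and a measured foliation, which underlies Lemma \ref{lem:descend}, was studied by Dumas \cite{Dum2}.

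The problem of minimizing $E$ resembles that of minimizing mean distortion \cite{AIMO}, and $q_X$ plays the part of the Hopf differential of a harmonic map \cite{Wolf}. The convex function $s$ on a polygon of slopes is analogous to the surface tension in the limit shape theorem for domino tilings \cite{CKP}.

Several questions are left open. We have not shown that the limit is a homeomorphism, or quasiconformal as in Lam's suggestion for tori. Corollary \ref{cor:diff} allows it to collapse horizontal segments, as it would if some disks stayed long. When $T$ has a vertex of degree less than six, we have proved convergence of the Schwarzians and of the local geometry, but only subsequential convergence of the maps. Finally, it would be interesting to find the energies that belong to the other discrete conformal structures in \cite{GS}.

\section{Appendix}
We state here the results from the literature on which the proofs depend.

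\subsection{Projective structures and quadratic differentials}
For a projective structure $F$, let $\varrho=\inf_D\varrho_D$. The infimum is over the open sets $D\subset\D$ that contain the given point and are mapped homeomorphically by $F$ onto a round disk, and $\varrho_D$ is the hyperbolic metric of $D$.

\begin{theorem}\label{thm:graft}
A projective structure on $X$ is obtained by grafting a hyperbolic surface $Y$ along a measured lamination $\lambda$, and the following hold.
\begin{enumerate}
\item \textup{(Thurston; see \cite{Dum})} The area of $\varrho$ on $X$ is $2\pi|\chi|+\ell_Y(\lambda)$.
\item \textup{(\cite[Theorem 3.4]{Tan})} $\ell_Y(\lambda)^2\leq\Ext_X(\lambda)\,(\ell_Y(\lambda)+4\pi|\chi|)$.
\item \textup{(\cite[proof of Lemma 4.1]{KMT2})} If the structure carries a circle packing and $\gamma$ is a closed path of $k$ edges in its nerve, then $i(\lambda,\gamma)\leq\pi k$.
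\end{enumerate}
\end{theorem}

A trajectory of a quadratic differential is \emph{regular} if it does not run into a zero.

\begin{proposition}[see \cite{Str}]\label{prop:strebel}
Lift a nonzero holomorphic quadratic differential $q$ on a closed surface to $\D$. All but countably many horizontal trajectories are regular, and these are properly embedded lines. Any two points are joined by a unique $|q|$-geodesic, which is a finite union of straight segments and minimizes $\int|\im\sqrt q\,|$. If it crosses a regular horizontal trajectory transversally, it meets it only once.
\end{proposition}

\subsection{Circle packings}

\begin{lemma}[Lemma 2.2 of \cite{HS93}]\label{lem:HS}
An orientation preserving homeomorphism between closed Euclidean disks that has no fixed point on the boundary has nonnegative fixed point index.
\end{lemma}

\begin{theorem}[\cite{Miz}]\label{thm:miz}
Each marked conformal torus has exactly one projective structure that carries a hexagonal packing by one circle. In particular, for $a\neq0$ the map $L_a$ is not complex linear, and $L_{a'}$ is a nonzero complex multiple of $L_a$ only if $a'=\pm a$.
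\end{theorem}

The second sentence follows from the first because the spiral with parameter $a$ is such a packing of $\C/L_a\Lambda$, with developing map $e^z$.

\begin{theorem}[Koebe-Andreev-Thurston; see \cite{CdV}]\label{thm:KAT}
Exactly one marked hyperbolic surface carries a packing by hyperbolic circles with nerve $T_n$, and this packing is unique. The map from hyperbolic radii to angle sums has nonsingular differential.
\end{theorem}

\begin{theorem}[\cite{BW} and \cite{SY}]\label{thm:BWSY}
The space of circle packings with nerve $T_n$ is a smooth manifold of dimension $3|\chi|$, on which the circles vary smoothly, and it immerses in the space of projective structures \cite[Theorem 1.1]{BW}. Its projection to Teichm\"uller space is proper \cite{SY}.
\end{theorem}

\subsection{Elliptic equations}
The following is the small perturbation theorem, applied to rescalings of $w$ minus its tangent plane.

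\begin{theorem}[Theorem 1.1 of \cite{Sav}]\label{thm:savin}
Let $H(\beta)$ be a smooth, compactly supported field of positive semidefinite symmetric matrices that is definite at $\beta_0$. Let $w$ be a continuous viscosity solution of $\tr(H(dw)D^2w)=0$ that has differential $\beta_0$ at $y_0$. Then $w$ is $C^{2,\alpha}$ near $y_0$.
\end{theorem}

\end{document}
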